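\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\Pf}{\mathfrak{P}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
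\DeclareMathOperator{\spn}{spn}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cm}{cm}
\DeclareMathOperator{\height}{ht}

\title[Representations in codimension two]{Representations of quadratic forms in codimension two and the hermitian obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the local-global conjecture for primitive representations of positive definite quadratic forms in codimension two. It is true in every odd rank and false in every even rank, and the only obstruction is complex multiplication by an order of small discriminant. Away from this obstruction we prove an effective asymptotic formula for the number of representations, with no splitting condition and uniformly in the representing form. We use the recently proved zero-free half-plane for Dirichlet $L$-functions, and the positive results hold over every totally real field with such a half-plane. The main step is an almost maximal entropy bound for toral periods. We deduce it, by the determinant method, from their non-concentration on hypersurfaces.
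\end{abstract}
\maketitle

\section{Introduction}

Let $q$ and $Q$ be positive definite integral quadratic forms in $m$ and $n$ variables. A \emph{primitive representation} of $q$ by $Q$ is an isometry of $(\Z^m,q)$ onto a direct summand of $(\Z^n,Q)$. Let $r(q,Q)$ be their number. Let $r(q,\spn Q)$ be the mean of $r(q,Q')$ over the classes $Q'$ in the spin genus of $Q$, weighted by $|\SO_{Q'}(\Z)|^{-1}$. We write $\min(q)$ for the least non-zero value of $q$, and $\disc$ for the Gram determinant.

Suppose that $\min(q)$ is large in terms of $Q$. For $n-m\geq3$, Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW} showed that $q$ is primitively represented by $Q$ as soon as this is possible locally. In codimension two there are spinor exceptions, and Kim, Wieser and Yang record the expected statement as follows.

\begin{conj}[{\cite[Conj.~1.1]{KWY}}]\label{conj}
Let $n=m+2$. There is $C(Q)$ such that $r(q,\spn Q)>0$ and $\min(q)\geq C(Q)$ imply $r(q,Q)>0$.
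\end{conj}

For $m=1$ this is a theorem of Duke and Schulze-Pillot \cite{DSP}; for totally real fields see the work of Cogdell, Piatetski-Shapiro and Sarnak \cite{Cog}. The main theorem of \cite{KWY} treats $m=2$ when $q$ is primitive and $-\disc(q)\disc(Q)$ is a non-zero square modulo two fixed odd primes. It gives $r(q,Q)\geq(\delta+o(1))r(q,\spn Q)$ for a small $\delta>0$, with no rate.

In this article we decide the conjecture in every rank. Put
\[
\varepsilon_A(x)=\exp\Big(-\frac{\log x}{A\log\log x}\Big).
\]

\begin{theorem}\label{thm:Z}
Let $n=m+2\geq 3$.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item Suppose that $m$ is odd, or that $4\mid n$ and $\disc(Q)$ is not a square, or that $m=2$ and $q$ is primitive. Then for $\min(q)\geq C(Q)$
\[
r(q,Q)=r(q,\spn Q)\big(1+O_Q(\varepsilon_A(\min(q)))\big).
\]
Here $A$ depends only on $n$, and all constants are effective. In particular Conjecture~\ref{conj} holds in these cases.
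\item For every even $m$, Conjecture~\ref{conj} fails for
\[
Q=x_1^2+\dots+x_{n-3}^2+2y^2+2yz+4z^2+7w^2.
\]
For $m=2$ one can take $q=7p(x^2+y^2)$ with infinitely many primes $p$.
\end{enumerate}
\end{theorem}

Part (1) follows from a finer theorem, which we state over a totally real field $F$ with ring of integers $\Ocal$ and trace $\Tr$. Throughout, $F$ is assumed to have the following property.
\begin{quote}
\textbf{(Z)} There is $\sigma\in[\frac12,1)$ such that for every quadratic extension $E/F$ the Dedekind zeta function $\zeta_E(s)$ has no zero with $\operatorname{Re}s>\sigma$.
\end{quote}
For $F=\Q$ this holds with $\sigma=7/8$: by the main theorem of the preprint \cite{OAI}, no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$. Theorem~\ref{thm:Z}(1) relies on that theorem. For its extension to Hecke $L$-functions over number fields see \cite{Liu}. We use (Z) only to find small split primes, in Corollary~\ref{cor:step}.

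All lattices are totally positive definite $\Ocal$-lattices whose bilinear form $\langle\cdot,\cdot\rangle$ takes values in $\Ocal$. Over $\Z$ this is achieved by doubling $q$ and $Q$. Let $\Delta(L)$ and $\min(L)$ be the determinant and the minimum of the $\Z$-lattice $(L,\Tr\langle\cdot,\cdot\rangle)$. Let $w(L')$ be proportional to $|\SO(L')|^{-1}$, with sum $1$ over the classes in a spin genus. Thus $r(M,\spn L)=\sum w(L')r(M,L')$.

A \emph{complex multiplication} on $L$ is an $\Ocal$-endomorphism $J$ with adjoint $J^*=-J$ and with $J^2=-d$ for some non-zero $d\in\Ocal$. Then $d$ is totally positive. Let $\cm(M,L)$ be the least value of $\Tr d$ such that $M$ and some lattice in the genus of $L$ both have a complex multiplication with square $-d$. Put $\cm(M,L)=\infty$ if there is no such $d$.

\begin{theorem}\label{thm:main}
There is an effective $A=A(F,\sigma,n)$ with the following property. Let $L$ and $M$ have ranks $n\geq3$ and $n-2$, and suppose that
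\[
\kappa:=\min\{\min(M),\cm(M,L)\}\geq(2\Delta(L))^A.
\]
Then
\begin{equation}\label{eq:main}
\sum_{L'\in\spn L}w(L')\,\big|r(M,L')-r(M,\spn L)\big|\leq\varepsilon_A(\kappa)\,r(M,\spn L),
\end{equation}
and $|r(M,L)-r(M,\spn L)|\leq(2\Delta(L))^A\varepsilon_A(\kappa)\,r(M,\spn L)$.
\end{theorem}

So the asymptotic formula holds for almost all of the spin genus beyond a polynomial threshold. It holds for every class beyond a threshold $\Delta^{O(\log\log\Delta)}$, where $\Delta=16\Delta(L)$.

We can also say what happens when $\cm(M,L)$ is small. The \emph{hermitian genus} of $(L,J)$ is the orbit of $L$ under the adelic isometries commuting with $J$. The following is the corrected form of Conjecture~\ref{conj}.

\begin{theorem}\label{thm:criterion}
There are effective $C_1,C_2$, depending on $F,\sigma,n,\Delta(L)$, with the following property. A lattice $M$ of rank $n-2$ with $\min(M)\geq C_2$ is primitively represented by $L$ if and only if there is a primitive embedding $M\subset L'$, with $L'\in\spn L$, for which one of the following holds.
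\begin{enumerate}[label=\textnormal{(\alph*)}]
\item No complex multiplication on $L'$ with $\Tr d\leq C_1$ preserves $M$.
\item Some complex multiplication $J$ on $L'$ with $\Tr d\leq C_1$ preserves $M$, and $L$ is isometric to a member of the hermitian genus of $(L',J)$.
\end{enumerate}
\end{theorem}

We do not obtain a power saving in $\kappa$. Our averages run over the divisors of one integer of size $\kappa^{O(1)}$, and $\varepsilon_A$ reflects the maximal order of the divisor function.

\begin{remark}[Mixing conjecture and sources of the method]
For $m=2$ and square $\disc(Q)$ the problem is tied to the mixing conjecture of Michel and Venkatesh. After work of Khayutin \cite{Kh} and of Blomer, Brumley and Khayutin \cite{BBK}, that conjecture was proved in qualitative form by K.-S.~Kim \cite{Kim}, also using a zero-free half-plane. Section~\ref{sec:LD} follows his version of Linnik's method: average over products of many split primes, bound the Haar measure of large deviations, and transfer this bound to the packet.

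In \cite{KWY,Kim} the necessary entropy comes from counting pairs of representations. We obtain it differently, and this is what allows arbitrary rank and base field. Section~\ref{sec:det} uses the determinant method \cite{BP,HB} in the manner of the inverse sieve theorems of Helfgott and Venkatesh \cite{HV} and of Walsh \cite{Wal}. Section~\ref{sec:nonconc} intersects a subvariety with its translates, as in the work of Edixhoven \cite{Ed} and of Klingler and Yafaev \cite{KY} on the Andr\'e--Oort conjecture. Equidistribution in stages is also used in \cite[\S3]{KWY}.
\end{remark}

\subsection{Structure of the article}
\begin{itemize}
\item In \S\ref{sec:translation} we deduce the positive results from a theorem on toral periods.
\item In \S\ref{sec:stages} we reduce that theorem to one step in a chain of subgroups.
\item In \S\ref{sec:LD} we reduce this step to an entropy bound.
\item In \S\ref{sec:det} we reduce the entropy bound to non-concentration on hypersurfaces, which is proved in \S\ref{sec:nonconc}.
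\item In \S\ref{sec:counter}, which is independent of the rest, we prove Theorem~\ref{thm:Z}(2).
\end{itemize}

\subsection{Some notations}
Implied constants are effective and depend only on $F,\sigma,n$. We write $\A_f$ for the finite adeles of $F$. For a totally definite $F$-group $H$, the compact space $[H]=H(F)\backslash H(\A_f)$ carries its invariant probability measure $m_H$.

\section{Translation into equidistribution of toral periods}\label{sec:translation}

Let $L$ be a lattice of rank $n$, let $V=FL$, and put $Q(v)=\langle v,v\rangle$.

\subsection{Special subgroups and heights}
Let $U\subset V$ be a subspace of dimension at least $2$. We view $\SO(U)$ as the subgroup of $\SO(V)$ acting trivially on $U^\perp$, and we extend other endomorphisms of $U$ by zero. A subgroup $H$ is \emph{special} if it is $\SO(U)$, or the centralizer $\Un(U,J)$ in $\SO(U)$ of a skew $J\in\End(U)$ with $J^2=-d\in F^\times$. We write $U_H=U$. If $\dim U=2$ the two kinds coincide and we call $H$ a \emph{plane torus}. Otherwise we call $H$ \emph{orthogonal} or \emph{unitary}.

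The Lie algebra $\hf$ of $H$ is spanned by the maps
\[
u\wedge u'\colon v\mapsto\langle v,u\rangle u'-\langle v,u'\rangle u\qquad(u,u'\in U),
\]
where $u'=Ju$ in the unitary case. A plane torus $\SO(W)$ lies in $H$ if and only if $W\subset U$ and, in the unitary case, $JW=W$.

The \emph{height} $\height(H)=\height_L(H)$ is the determinant of the $\Z$-lattice $\hf\cap\End(L)$ for the positive definite integral form $-\operatorname{tr}_\Q(xy)$. For $\gamma\in\SO(V)(F)$ and $g\in H(\A_f)$ we have
\begin{equation}\label{eq:htinv}
\height_{\gamma L}(\gamma H\gamma^{-1})=\height_L(H)=\height_{gL}(H),
\end{equation}
because the three lattices concerned are locally isometric.

Fix a Minkowski reduced $\Z$-basis of $L$. A vector or an endomorphism has \emph{size} at most $R$ if its coordinates have numerators and denominators at most $R$ in absolute value. A $\Q$-subspace has size at most $R$ if it has such a basis. Let $R\geq\max(2,\Delta(L))$. The basis is almost orthogonal, with lengths between $1$ and $O(R^{1/2})$. So for elements of $L$ or $\End(L)$, having size $R^{O(1)}$ is the same as having norm $R^{O(1)}$. This applies in particular to multiplication by a fixed basis of $\Ocal$. By Cramer's rule, products, adjoints, kernels, images, intersections, orthogonal complements and commutants of objects of size $R^{O(1)}$ have size $R^{O(1)}$.

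By reduction theory, $\height(H)\leq R^{O(1)}$ if and only if $\hf$ has size $R^{O(1)}$. Now $U=\hf V$, and in the unitary case $J$ spans the centre of $\hf$. So this is also equivalent to $U$ and a suitable multiple $J\in\End(L)$ having size $R^{O(1)}$. We always normalize $J$ in this way.

\begin{lemma}\label{lem:heights}
Let $R\geq\max(2,\Delta(L))$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item There are at most $R^{O(1)}$ special subgroups of height at most $R$.
\item If $\height(H)\leq R$, then $H(\A_f)L$ consists of at most $R^{O(1)}$ orbits of $H(F)$.
\item Let $\SO(W)\subset H\subsetneq\SO(V)$ with $\dim W=2$ and $\height(H)\leq R$, and put $M=L\cap W^\perp$. If $U_H\neq V$, then $\min(M)\leq R^{O(1)}$. If $U_H=V$, then $L$ has a complex multiplication with $\Tr d\leq R^{O(1)}$ which preserves $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (c) follow from the preceding discussion, since $U_H^\perp\subset W^\perp$ and $J$ preserves $W^\perp$.

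For (b), choose vectors of norm $R^{O(1)}$ in $L$ that form a basis of $U_H^\perp$. These vectors lie in every $L'\in H(\A_f)L$, and $J$ preserves $L'$. Record their coordinates, the matrix of $J$ and the $\Ocal$-valued Gram matrix in a reduced $\Z$-basis of $L'$. There are $R^{O(1)}$ possible records. Two lattices with the same record differ by an $F$-linear isometry that fixes $U_H^\perp$ pointwise and commutes with $J$. The group of these isometries contains $H(F)$ with index at most $2$.
\end{proof}

\subsection{Characters}
Let $H^+\subset H(\A_f)$ be the kernel of the spinor norm $\sn$ if $H$ is orthogonal, the kernel of the hermitian determinant if $H$ is unitary, and trivial if $H$ is a plane torus. Let $\widehat H$ be the group of characters of $H(\A_f)$ trivial on $H(F)H^+$. Let $\pi_H$ be the orthogonal projection of $L^2([H])$ onto their closed span. On functions invariant under a compact open subgroup $K$, it is the average over the cosets of $H(F)H^+K$. A function has \emph{level $L$} if it is right invariant under the stabilizer of $L$.

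If $T\subsetneq H$ is a plane torus, $\chi\in\widehat T$ and $f$ has level $L$, then
\begin{equation}\label{eq:chars}
\int_{[T]}(\pi_Hf)\chi=\sum_{\psi\in\widehat H,\ \psi|_T=\chi}\ \int_{[H]}f\psi .
\end{equation}

\begin{lemma}\label{lem:chars}
Let $E/F$ be the quadratic extension splitting $T$, with character $\omega_E$. The kernel of the restriction $\widehat H\to\widehat T$ is trivial if $H$ is unitary, and is $\{1,\omega_E\circ\sn\}$ if $H$ is orthogonal.
\end{lemma}

\begin{proof}
In the unitary case the determinant maps $T$ isomorphically onto $\Un(1)$. In the orthogonal case $\sn$ is onto at every finite place, and $\sn(H(F))$ consists of the totally positive elements \cite[91:6, 101:8]{OM}. The spinor norms from $T(\A_f)$ are the norms from $E$. The claim follows from class field theory.
\end{proof}

\subsection{From toral periods to representations}

\begin{theorem}\label{thm:periods}
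There is $A$ with the following property. Let $T\subsetneq G$ be a plane torus and a special subgroup, and let $B\geq\max(2,\Delta(L),\height(G))$. Suppose that $\kappa\geq B^A$, and that $\height(H)\geq\kappa$ for all special $H$ with $T\subset H\subsetneq G$. If $f$ is a function of level $L$ on $[G]$ with $|f|\leq1$ and $\pi_Gf=0$, then
\[
\Big|\int_{[T]}f\chi\Big|\leq\varepsilon_A(\kappa)\qquad\text{for all }\chi\in\widehat T.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:periods}]
Let $G=\SO(V)$. The genus, spin genus and class of $L$ are its orbits under $G(\A_f)$, $G(F)G^+$ and $G(F)$. On functions of the class, $\pi_G$ is the $w$-mean over each spin genus.

We may assume that $M\subset V$. Put $T=\SO(M^\perp)$, and let $\mathcal L$ be the set of lattices $L'$ in the genus with $L'\cap FM=M$. By Witt's theorem every isometric embedding $FM\to V$ extends to an element of $G(F)$, unique up to $T(F)$. Hence for every function $\phi$ on the classes of the genus
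\begin{equation}\label{eq:unfold}
\sum_{L'}\frac{r(M,L')\phi(L')}{|\SO(L')|}
=\sum_{L'\in T(F)\backslash\mathcal L}\frac{\phi(L')}{|T(F)\cap\SO(L')|}
=\sum_jv_j\int_{[T]}\phi(tL_j)\,dt.
\end{equation}
Here the $L_j$ represent the $T(\A_f)$-orbits in $\mathcal L$, and the $v_j>0$ do not depend on $\phi$.

The spin genera form a torsor under an abelian group, of order $g$ say, and $T(\A_f)$ acts through a homomorphism to this group. So $\int_{[T]}1_{\spn L}(tL_j)\,dt$ is either $0$ or at least $1/g$. All units are spinor norms of automorphisms of $L_\pf$ when $\pf\nmid2\Delta(L)$ \cite[92:5]{OM}. Therefore $\log g$ is at most a constant times the number of prime factors of $2\Delta(L)$. With $\Delta=16\Delta(L)$ this gives $\log g\ll\log\Delta/\log\log\Delta$.

Let $\phi$ vanish outside $\spn L$. On $\spn L$ let it be the sign of $r(M,L')-r(M,\spn L)$ minus the $w$-mean of that sign. By Lemma~\ref{lem:heights}(c) there is $c\gg1$ such that $\height_{L_j}(H)\geq\kappa^c$ for all special $H$ with $T\subset H\subsetneq G$. So Theorem~\ref{thm:periods}, whose constant we call $A'$, bounds each integral in \eqref{eq:unfold} by $2\varepsilon_{A'}(\kappa^c)$. The integral vanishes if the orbit misses $\spn L$. Comparing with \eqref{eq:unfold} for $1_{\spn L}$, we find that the left side of \eqref{eq:main} is at most $2g\,\varepsilon_{A'}(\kappa^c)\,r(M,\spn L)$.

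For $A$ large and $\kappa\geq(2\Delta(L))^A$ we have $2g\,\varepsilon_{A'}(\kappa^c)\leq\varepsilon_A(\kappa)$, which proves \eqref{eq:main}. The last assertion follows because $|\SO(L)|\ll1$, so that $w(L)\geq(2\Delta(L))^{-O(1)}$ by Lemma~\ref{lem:heights}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}(1)]
A lattice of rank $n$ with a complex multiplication spans an orthogonal sum of planes $\langle a,ad\rangle$. So $n$ is even, and the discriminant is $d^{n/2}$ up to squares. Hence $\cm=\infty$ in the first two cases.

If $q=ax^2+bxy+cy^2$ is primitive, its skew endomorphisms are the rational multiples of $\big(\begin{smallmatrix}-b&-2c\\2a&b\end{smallmatrix}\big)$. This matrix has square $-4\disc(q)$, and the greatest common divisor of its entries is at most $2$. Hence $\cm\geq\disc(q)\geq\frac34\min(q)^2$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
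For necessity take $L'=L$. For sufficiency put $T=\SO(M^\perp)$, and note that $M$ is primitive in $tL'$ for all $t\in T(\A_f)$.

In case (a), apply Lemma~\ref{lem:heights}(c) and Theorem~\ref{thm:periods} to the lattice $L'$, with $G=\SO(V)$ and the function $1_{\text{class of }L}-w(L)1_{\spn L}$. If $C_1$ is large and $C_2\geq C_1$, then $tL'$ lies in the class of $L$ with probability at least $w(L)/(2g)$.

In case (b), take $G=\Un(V,J)$. Its height is at most $B=(2\Delta(L)C_1)^{O(1)}$. A proper special subgroup $H$ of $G$ has $U_H\neq V$, by dimension. If $H\supset T$, its height is therefore large when $C_2$ is large. Let $f$ be the indicator function of a $G(F)$-orbit in the hermitian genus. By \eqref{eq:chars} and Lemmas~\ref{lem:heights}(b) and~\ref{lem:chars}, we have $\int_{[T]}\pi_Gf=\int_{[G]}f\geq B^{-O(1)}$. Theorem~\ref{thm:periods}, applied to $f-\pi_Gf$, gives $\int_{[T]}f>0$ once $C_2$ is large in terms of $B$.
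\end{proof}

\section{Equidistribution in stages}\label{sec:stages}

The next theorem is proved in \S\S\ref{sec:LD}--\ref{sec:nonconc}. It does not use (Z).

\begin{theorem}\label{thm:step}
There is $A_0$ with the following property. Let $T\subsetneq H$ be a plane torus and a special subgroup, let $E$ be the splitting field of $T$, and let $B,P,R,X\geq2$. Assume:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\Delta(L)\leq B$, $\height(H)\leq B$ and $\height(T)\leq R$;
\item $\height(H')\geq X$ for all special $H'$ with $T\subset H'\subsetneq H$;
\item $P\geq(\log R)^{A_0}$, $X\geq(BP)^{A_0}$, and at least $P^{1-1/A_0}$ rational primes $p\leq P$ are norms of ideals of $E$.
\end{enumerate}
Then for every $f$ of level $L$ on $[H]$ with $|f|\leq1$, and every $\chi\in\widehat T$,
\begin{equation}\label{eq:step}
\Big|\int_{[T]}(f-\pi_Hf)\chi\Big|\leq P\exp\Big(-\frac{\log X}{A_0\log P}\Big).
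\end{equation}
\end{theorem}

\begin{cor}\label{cor:step}
There is $A_1$ with the following property. Assume \textnormal{(i)}, \textnormal{(ii)}, $R\geq16$ and $\log X\geq A_1(\log B+(\log\log R)^2)$. Then the left side of \eqref{eq:step} is at most $\exp(-\log X/(A_1\log\log R))$.
\end{cor}

\begin{proof}
The hypotheses give $B\leq X\leq R$. So the plane of $T$ has size $R^{O(1)}$, and the absolute discriminant of $E$ satisfies $d_E\leq R^{O(1)}$. By (Z) and the explicit formula \cite{LO},
\[
\sum_{N\Pf^j\leq P}\log N\Pf=P+O\big(P^{\sigma}\log P\,\log(d_EP)\big).
\]
If $P=(\log R)^C$ with $C$ a large constant, then $\gg P/\log P$ rational primes up to $P$ are norms. So (iii) holds when $A_1$ is large, and the factor $P$ in \eqref{eq:step} is absorbed.
\end{proof}

The corollary says nothing if $T$ lies in a subgroup of very small height. We will therefore pass to that subgroup, and then replace it by a generic torus of its own.

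\begin{lemma}\label{lem:generic}
Let $H$ be orthogonal or unitary, and let $X\geq\max(2,\Delta(L),\height(H))$. There is a plane torus $T'\subset H$ of height at most $X^{O(1)}$ such that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item every special subgroup of height at most $X$ that contains $T'$ contains $H$;
\item no non-trivial character in $\widehat H$ of level $L$ is trivial on $T'(\A_f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Lambda=L\cap U_H$. We take $T'$ with Lie algebra spanned by $u\wedge u'$, where $u,u'\in\Lambda$, and $u'=Ju$ in the unitary case. In that case (b) is automatic by Lemma~\ref{lem:chars}.

In the orthogonal case choose a rational prime $p\leq X^{O(1)}$ not dividing $2\Delta(\Lambda)$, and a prime $\pf\mid p$ with uniformizer $\varpi$. Then $\Lambda_\pf$ is unimodular of rank at least $3$, and it splits $L_\pf$. It contains a hyperbolic pair $e,e'$ and a vector $z\perp e,e'$ of unit norm. Restrict $(u,u')$ to a residue class modulo $p^2$ that is congruent to $(z,e+\varpi e')$ modulo $\pf^2$. The Gram determinant of $u,u'$ then has valuation one, so the splitting field of $T'$ ramifies at $\pf$. Every unit at $\pf$ is a spinor norm from $\SO(\Lambda_\pf)$, so Lemma~\ref{lem:chars} gives (b).

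For each special $H'\not\supset H$ of height at most $X$, choose a $\Q$-linear form that vanishes on the Lie algebra of $H'$ but not on $\hf$. Choose one more non-zero form on $\hf$, to ensure $u\wedge u'\neq0$. Evaluated at $u\wedge u'$, each form is a non-zero quadratic polynomial in the coordinates of $(u,u')$, respectively of $u$. By Lemma~\ref{lem:heights}(a) their product has degree at most $X^{O(1)}$. So it is non-zero at some point of size $X^{O(1)}$ in the prescribed residue class. This gives (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periods} assuming Theorem~\ref{thm:step}]
For special $H\subset G$ put
\[
S(H)=\sup_{\psi\in\widehat H}\Big|\int_{[H]}f\psi\Big|,
\]
so that $S(G)=0$. Put $\varepsilon=\varepsilon_{6A_1}(\kappa)$. As $\kappa\geq2^A$, we may take $\kappa$ large. We claim that for every special $H$ with $T\subset H\subsetneq G$ there is a special $H'$ with
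\begin{equation}\label{eq:claim}
H\subsetneq H'\subset G\quad\text{and}\quad S(H)\leq2S(H')+2\varepsilon.
\end{equation}
Using this at most $\dim G$ times gives $S(T)\ll\varepsilon$, which proves the theorem.

Let $\varrho=\log\height(H)\geq\log\kappa$. If $H=T$, put $T'=T$. Otherwise take $T'$ from Lemma~\ref{lem:generic} with $X=\exp(\varrho^2)$. We apply Corollary~\ref{cor:step} to $T'$, always with $R=\exp(\varrho^3)$, so that $\log\log R=3\log\varrho$. First,
\begin{equation}\label{eq:down}
S(H)\leq S(T')+\varepsilon.
\end{equation}
Indeed, let $H\neq T$. Only characters $\psi$ of level $L$ contribute to $S(H)$. For these, \eqref{eq:chars} and Lemma~\ref{lem:generic}(b) give $\int_{[H]}f\psi=\int_{[T']}(\pi_Hf)\psi$. The corollary with $B=e^\varrho$ and $X=\exp(\varrho^2)$ now gives \eqref{eq:down}.

\textsc{Case 1:} $\log\kappa\geq\varrho^{1/2}$. A proper special subgroup of $G$ containing $T'$ either contains $H$ or has height above $\exp(\varrho^2)$. In both cases its height is at least $\kappa$. Also $\log\log R\leq6\log\log\kappa$. The corollary for $T'\subset G$ with $X=\kappa$ gives $S(T')\leq\varepsilon$. So \eqref{eq:claim} holds with $H'=G$.

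\textsc{Case 2:} $\log\kappa<\varrho^{1/2}$. Define $X_j$ by $\log X_j=\varrho^{1/2}(\log\varrho)^{2j}$. Put $H_0=G$, whose height is at most $X_0$. As long as possible, choose a special $H_{j+1}$ with $T'\subset H_{j+1}\subsetneq H_j$ and height at most $X_{j+1}$. This stops at some $H'=H_j$ with $j\leq\dim G$. Since $X_j<\height(H)$, the group $H'$ contains $H$ and differs from it.

The corollary applies to $T'\subset H'$ with $B=X_j$ and $X=X_{j+1}$, and its bound is at most $1/X_j\leq\varepsilon$. By \eqref{eq:chars} and Lemma~\ref{lem:chars} we get $S(T')\leq2S(H')+\varepsilon$. With \eqref{eq:down} this proves \eqref{eq:claim}.
\end{proof}

\section{Large deviations and reduction to entropy}\label{sec:LD}

Until the end of \S\ref{sec:nonconc} we keep the hypotheses of Theorem~\ref{thm:step}. The constant $A_0$ is chosen last, and no implied constant depends on it. Taking $H'=T$ in (ii) shows that $X\leq R$. In particular $P$, $R$ and $X$ are large.

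\subsection{The isotropic line of a point}
Write $T=\SO(W)$, $U=U_H$ and $\mu=m_T$. Fix an isotropic line $\ell\subset W\otimes E$. If $H$ is orthogonal, put $U^+=U\otimes E$. If $H$ is unitary, let $U^+\subset U\otimes E$ be the eigenspace of $J$ containing $\ell$. Let $Z$ be the variety of isotropic lines in $U^+$. It is a smooth quadric in the first case and $\mathbb P(U^+)$ in the second. It is irreducible of dimension $\delta\geq1$, and the derived group of $H$ acts transitively on it over $\overline E$.

Let $K\subset H(\A_f)$ be the group of elements that preserve $L$ and act trivially on $L/3L$. The group $1+3\overline\Z_3$ is torsion free, so $K$ acts freely on $[H]$. Let $g_1,\dots,g_h$ represent the orbits, and put $L_i=g_iL$. By Lemma~\ref{lem:heights}(b), $h\leq B^{O(1)}$.

For $y=T(F)t\in[T]$ there are unique $i=i(y)$, $\gamma_t\in H(F)$ and $k_y\in K$ with
\begin{equation}\label{eq:coord}
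\gamma_tt=g_ik_y.
\end{equation}
Put $\ell(y)=\gamma_t\ell\in Z(E)$ and $W_y=\gamma_tW$. These are locally constant functions of $y$. By \eqref{eq:htinv}, $\height_{L_i}(H)\leq B$ and $\height_{L_i}(\SO(W_y))\leq R$. So $W_y$ has a basis $u,u'\in L_i$ of size $R^{O(1)}$. For a suitable choice of the square root, $\ell(y)$ is spanned by
\[
v_y=\Big(-\langle u,u'\rangle+\sqrt{\langle u,u'\rangle^2-Q(u)Q(u')}\Big)u+Q(u)u'\in L_i\otimes_\Ocal\Ocal_E.
\]
From now on, the \emph{coordinates} of a vector are its inner products with the reduced basis of $L_i$. Those of $v_y$ lie in $\Ocal_E$, and all their conjugates are bounded by $R^{O(1)}$.

\subsection{Split primes}
From the primes in (iii) discard those below $P^{1/2}$ and those dividing $6d_E\Delta(L)\Delta(L\cap U)\Delta(L\cap W)$. In the unitary case discard also those dividing the norm of $d$. The remaining set $\Pcal$ has at least $\frac12P^{1-1/A_0}$ elements.

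For $p\in\Pcal$ fix a prime $\Pf$ of $E$ of norm $p$, lying over $\pf$. Then $E_\Pf=F_\pf=\Q_p$. A subscript $p$ denotes completion at this one place. We write $\ell_p(y)\subset L_{i,p}/pL_{i,p}$ for the reduction of $\ell(y)$, where $i=i(y)$.

The lattices $L_p\cap W_p$ and $L_p\cap U_p$ are unimodular. So the factor $K_p$ of $K$ is the hyperspecial group $\SO(L_p\cap U_p)$ or $\GL(L_p\cap U_p^+)$. Moreover $L_p\cap W_p$ has a hyperbolic basis $e,e'$ with $e$ spanning $\ell$. Define $t_p\in T(F_\pf)$ by $t_pe=p^{-1}e$ and $t_pe'=pe'$. Let $K'_p\subset K_p$ be the stabilizer of the line $\ell$ modulo $p$.

\begin{lemma}\label{lem:local}
We have $[K_p:K_p']\leq4p^\delta$, $K_p'\subset t_pK_pt_p^{-1}$ and $K_p\subset K_p'H^+$.
\end{lemma}

\begin{proof}
A smooth quadric or a projective space of dimension $\delta$ has at most $4p^\delta$ points over $\mathbb F_p$. This gives the first claim. For the second, note that
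\[
t_pL_p=\Z_p\,p^{-1}e+\{v\in L_p:\langle v,e\rangle\in p\Z_p\}.
\]
An element of $K_p'$ sends $e$ to an isotropic vector $ce+pv$ with $c$ a unit. Isotropy forces $\langle v,e\rangle\in p\Z_p$, so this element preserves $t_pL_p$. Finally, the spinor norms or determinants of elements of $K_p$ are units, and all units occur on $T(F_\pf)\cap K_p\subset K_p'$.
\end{proof}

We use property $(\tau)$ in the following standard uniform form; compare \cite[\S4]{EMMV}. There is $\tau\in(0,1]$, depending only on $n$, such that
\begin{equation}\label{eq:gap}
\Big|\int_{[H]}\phi(xt_p)\overline{\psi(x)}\,dx\Big|\ll p^{-\tau}\|\phi\|_{L^2}\|\psi\|_{L^2}
\end{equation}
for all $K_p$-invariant $\phi,\psi\in\ker\pi_H$. We recall the reason. By strong approximation, $\ker\pi_H$ has no non-zero vector fixed by the image of $\mathrm{Spin}(U_p)$, respectively $\mathrm{SL}(U_p^+)$. Some root takes the value $p$ on $t_p$. For $\SO_r$ with $r\geq5$ and $\Un_r$ with $r\geq3$ the local group has semisimple rank at least two, and \eqref{eq:gap} follows from \cite[Thm.~1.1]{Oh}. For $\SO_3$, $\SO_4$ and $\Un_2$ it follows from the Jacquet--Langlands correspondence and the bound of Gelbart and Jacquet \cite{GJ}.

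Put $\theta=\tau/27$.

\subsection{The entropy bound}
Given distinct $p_1,\dots,p_k\in\Pcal$, let $K'\subset K$ be obtained by replacing each $K_{p_j}$ with $K'_{p_j}$. A \emph{cell} is the preimage in $[T]$ of a $K'$-orbit in $[H]$. By \eqref{eq:coord} we have $\ell(y)=g_ik_y\ell$ at each $p\in\Pcal$. So the cells are the fibres of $y\mapsto(i(y),\ell_{p_1}(y),\dots,\ell_{p_k}(y))$.

\begin{proposition}[Almost maximal entropy]\label{prop:entropy}
There is $c_0\gg1$ with the following property. Let $k=\lfloor c_0\log X/\log P\rfloor$. For some distinct $p_1,\dots,p_k\in\Pcal$, the cells of measure greater than $P^{-(\delta-2\theta)k}$ have total measure at most $2^{-k}$.
\end{proposition}

This is proved in \S\ref{sec:det}. Fix such primes, and define
\[
f_0=f-\pi_Hf,\qquad f_j(x)=\tfrac12\big(f_{j-1}(x)+\chi(t_{p_j})f_{j-1}(xt_{p_j})\big).
\]
Then $|f_j|\leq2$, $\pi_Hf_j=0$, and $\int_{[T]}f_j\chi$ does not depend on $j$. The function $f_{j-1}$ is $K_{p_j}$-invariant. All $f_j$ are $K'$-invariant by Lemma~\ref{lem:local}.

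\begin{lemma}\label{lem:LD}
We have $m_H\{|f_k|>P^{1/2}(0.9)^k\}\leq P^{-3\theta k}$.
\end{lemma}

\begin{proof}
Call the cosets of $H(F)H^+K=H(F)H^+K'$ in $[H]$ \emph{components}. Write $\Av_C$ for the mean over a component $C$, and put $\|\phi\|_s=\max_C(\Av_C|\phi|^s)^{1/s}$. Translation permutes the components.

Let $\lambda=P^{-9\theta}=P^{-\tau/3}$, $p=p_j$ and $t=t_p$. Let $\phi,\psi$ be invariant under $K'$ and $K_p$. Apply \eqref{eq:gap} to $(\phi-\pi_H\phi)1_{Ct}$ and $(\psi-\pi_H\psi)1_C$. Since $p\geq P^{1/2}$ and $P$ is large, we get
\begin{equation}\label{eq:gapC}
\big|\Av_C\,\phi(xt)\overline{\psi(x)}\big|\leq|\Av_{Ct}\phi|\,|\Av_C\psi|+\lambda\|\phi\|_2\|\psi\|_2.
\end{equation}
In particular $\|f_j\|_2^2\leq\frac{1+\lambda}2\|f_{j-1}\|_2^2$, so $\|f_j\|_2\leq2(0.75)^j$.

Define $s$ by $2^{-s/2}=\lambda$; we may assume $s\geq22$. Put $u=2\lambda^{-1/2}(0.75)^{j-1}$ and $\phi=|f_{j-1}|1_{\{|f_{j-1}|>u\}}$. The support of $\phi$ has relative measure at most $\lambda$ in each component. By Cauchy--Schwarz, $\Av_C\phi^{s/2}\leq\lambda^{1/2}\|\phi\|_s^{s/2}$ for every $C$. So \eqref{eq:gapC} gives
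\[
\Av_C\big(\phi(x)\phi(xt)\big)^{s/2}\leq2\lambda\|\phi\|_s^s.
\]
For $a,b\geq0$, distinguishing whether or not $a/2\leq b\leq2a$, one has
\[
\Big(\frac{a+b}2\Big)^s\leq\Big(\frac34\Big)^s\big(a^s+b^s+2^{s/2}(ab)^{s/2}\big).
\]
Hence $\|\frac12(\phi+\phi(\cdot\,t))\|_s\leq4^{1/s}\cdot0.75\|\phi\|_s\leq0.8\|\phi\|_s$. It follows that $\|f_j\|_s\leq u+0.8\|f_{j-1}\|_s$. By induction,
\[
\|f_k\|_s\leq(2+40\lambda^{-1/2})(0.8)^k\leq P^{1/2}(0.8)^k.
\]
Markov's inequality bounds the measure in question by $(8/9)^{sk}\leq\lambda^{k/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step} assuming Proposition~\ref{prop:entropy}]
Every $K'$-orbit has $m_H$-measure at least $h^{-1}(4P^\delta)^{-k}$. So the set in Lemma~\ref{lem:LD} consists of at most $h4^kP^{(\delta-3\theta)k}$ orbits. By Proposition~\ref{prop:entropy}, its preimage in $[T]$ has measure at most $2^{-k}+h4^kP^{-\theta k}$. For $A_0$ large we have $h\leq P^{\theta k/2}$ and $P^{\theta/2}\geq8$, so this is at most $2^{1-k}$. Therefore
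\[
\Big|\int_{[T]}f_0\chi\Big|=\Big|\int_{[T]}f_k\chi\Big|\leq P^{1/2}(0.9)^k+2^{2-k},
\]
which implies \eqref{eq:step}.
\end{proof}

\section{Reducing the entropy bound to non-concentration on hypersurfaces}\label{sec:det}

The following is proved in \S\ref{sec:nonconc}.

\begin{proposition}\label{prop:nonconc}
There is $c_1\gg1$ with the following property. Let $\Psi$ be a homogeneous polynomial over $\overline E$ of degree at most $P$ that does not vanish identically on $Z$. Then for every $i$
\[
\mu\{y:i(y)=i,\ \Psi(v_y)=0\}\leq X^{-2c_1}.
\]
\end{proposition}

We first deduce that the reductions of any large part of the packet spread out.

\begin{lemma}\label{lem:det}
Let $\Ycal\subset[T]$ be a set on which $i(y)$ is constant, with $\mu(\Ycal)\geq X^{-c_1}$. Let $\nu$ be the normalized restriction of $\mu$ to $\Ycal$. Call $y\in\Ycal$ \emph{$p$-heavy} if $\nu\{y':\ell_p(y')=\ell_p(y)\}\geq P^{-\delta+\theta}$. Then
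\[
\frac1{|\Pcal|}\sum_{p\in\Pcal}\nu\{y\text{ is $p$-heavy}\}\leq P^{-\theta/(4\delta)}.
\]
\end{lemma}

\begin{proof}
Choose $\delta+1$ coordinates that are algebraically independent on the cone over $Z$. Let $\Psi_1,\dots,\Psi_s$ be the monomials in them of degree $a=\lceil P^{1-\theta/(2\delta)}\rceil$. Then $s\asymp P^{\delta-\theta/2}$. Draw $y_1,\dots,y_s$ independently according to $\nu$, and put
\[
D=\det\big(\Psi_b(v_{y_j})\big)_{b,j}\in\Ocal_E.
\]
The columns before the $j$-th are annihilated by a non-zero linear combination of the $\Psi_b$. By Proposition~\ref{prop:nonconc}, the $j$-th column lies in their span with probability at most $X^{-c_1}$. So $D=0$ with probability at most $sX^{-c_1}$. If $D\neq0$, then $\log|N_{E/\Q}D|\ll sa\log R$.

Let $n_p$ be the number of $j$ for which $y_j$ is $p$-heavy. These points have at most $P^{\delta-\theta}$ different reductions $\ell_p$. Columns with the same reduction span a space of dimension at most one modulo $\Pf$. So the matrix has corank at least $n_p-P^{\delta-\theta}$ modulo $\Pf$, and $\operatorname{ord}_\Pf D$ is at least this number. If $D\neq0$, it follows that
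\[
\sum_{p\in\Pcal}n_p\ll|\Pcal|P^{\delta-\theta}+sa\log R.
\]
The sum is always at most $s|\Pcal|$. Take expectations and divide by $s|\Pcal|$. The average in the lemma is then
\[
\ll P^{-\theta/2}+\frac{a\log R}{|\Pcal|}+sX^{-c_1}\ll P^{-\theta/(2\delta)+2/A_0}+P^{\delta-c_1A_0}.
\]
This suffices for $A_0$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy} assuming Proposition~\ref{prop:nonconc}]
Take $c_0=c_1/\delta$, so that $X^{-c_1}\leq P^{-\delta k}$. Since $k\ll\log R$, we have $k\leq|\Pcal|/2$. Draw $p_1,\dots,p_k$ uniformly from $\Pcal$ without repetition, and independently draw $y$ according to $\mu$. Let $\Ycal_j$ be the cell of $y$ for $p_1,\dots,p_j$. Call the step $j$ \emph{slow} if
\[
\mu(\Ycal_{j-1})\geq X^{-c_1}\quad\text{and}\quad\mu(\Ycal_j)\geq P^{-\delta+\theta}\mu(\Ycal_{j-1}).
\]
Condition on $p_1,\dots,p_{j-1}$ and $\Ycal_{j-1}$, which determine all earlier steps. By Lemma~\ref{lem:det}, step $j$ is then slow with probability at most $2P^{-\theta/(4\delta)}$. So the probability of at least $\theta k/\delta$ slow steps is at most
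\[
2^k\big(2P^{-\theta/(4\delta)}\big)^{\theta k/\delta}\leq2^{-k}.
\]
If there are fewer slow steps, then either $\mu(\Ycal_k)<X^{-c_1}$ or $\mu(\Ycal_k)\leq P^{-(\delta-\theta)(1-\theta/\delta)k}$. Both bounds are at most $P^{-(\delta-2\theta)k}$. Some choice of the primes does at least as well as the average.
\end{proof}

\section{Non-concentration on hypersurfaces}\label{sec:nonconc}

In this section we prove Proposition~\ref{prop:nonconc}. Put $D_{\delta-1}=2P$ and $D_{j-1}=D_j^2$, so that all $D_j\leq P^{O(1)}$. For $0\leq j<\delta$ let $\eta_j$ be the supremum of the measures of the sets
\[
\Ycal=\{y:i(y)=i,\ \ell(y)\in Z'\}.
\]
Here $i$ is arbitrary, and $Z'\subset Z$ is an irreducible subvariety over $\overline E$ of dimension at most $j$ and degree at most $D_j$. Put $\eta_{-1}=0$. We will show that, for some $C=O(1)$,
\begin{equation}\label{eq:rec}
\eta_j\leq BP\,(\eta_{j-1}+X^{-1})^{1/C}.
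\end{equation}
This gives $\eta_{\delta-1}\leq(BP)^{O(1)}X^{-1/C^\delta}$. The degrees of the components of $Z\cap\{\Psi=0\}$ add up to at most $2P$, and $X\geq(BP)^{A_0}$. So the proposition follows.

Fix $i$ and $Z'$, and put $\eta=\mu(\Ycal)$. We may assume $\eta\geq1/X$. Put $N=BP/\eta$, so that $N\leq R^2$. Sizes now refer to $L_i$. To prove \eqref{eq:rec} we must show that $\eta_{j-1}\geq N^{-O(1)}$ or $X\leq N^{O(1)}$.

\subsection{Rational symmetries of $Z'$}

\begin{lemma}\label{lem:symm}
Either $\eta_{j-1}\geq N^{-O(1)}$, or there are a point $y\in\Ycal$, a set $\Pcal'\subset\Pcal$ with at least $(\log R)^2$ elements, and elements $\gamma_p\in H(F)$ for $p\in\Pcal'$, such that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\gamma_pZ'=Z'$, and $\gamma_p$ is congruent to $1$ modulo $3$ on $L_i\otimes\Z_3$;
\item $a_p\gamma_p\in\End(L_i)$ for some positive integer $a_p\leq N^{O(1)}$;
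\item $\gamma_p=g\,t_p\,g'^{-1}$ in $H(F_\pf)$, where $g,g'\in H(F_\pf)$ map $L_p$ onto $L_{i,p}$ and $g\ell=\ell(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k\geq1$ be minimal with $|\Pcal|^{-k/2}\leq\eta/2$. Then $P^k\leq N^{O(1)}$ and $k\ll\log R$. Let $\Gamma$ be the set of $\gamma\in H(F)$ with $a\gamma\in\End(L_i)$ for some positive integer $a\leq P^{2k}$. These isometries have size $N^{O(1)}$, so $|\Gamma|\leq N^{O(1)}$.

Call $y\in\Ycal$ \emph{exceptional} if $\ell(y)\in\gamma Z'$ for some $\gamma\in\Gamma$ with $\gamma Z'\neq Z'$. The components of $Z'\cap\gamma Z'$ then have dimension less than $j$. By B\'ezout's theorem their degrees add up to at most $D_{j-1}$. So the exceptional set has measure at most $N^{O(1)}\eta_{j-1}$. If this measure is at least $\eta^2/2$, the first alternative holds. Assume that it is smaller.

Let $S,S'$ be independent uniformly random $k$-element subsets of $\Pcal$, and put $t_S=\prod_{p\in S}t_p$. Cauchy--Schwarz for the function $y\mapsto\Pr(yt_S\in\Ycal)$, together with the invariance of $\mu$, gives
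\[
\int_{\Ycal}\Pr\big(yt_St_{S'}^{-1}\in\Ycal\big)\,d\mu(y)\geq\eta^2.
\]
So there are a non-exceptional $y\in\Ycal$ and a set $S'$ such that $yt_St_{S'}^{-1}\in\Ycal$ for a proportion at least $\eta/2$ of all $S$. If the union of these $S$ has $u$ elements, then $(u/|\Pcal|)^k\geq\eta/2$, so $u\geq|\Pcal|^{1/2}$. Let $\Pcal'$ be this union with $S'$ removed. It has at least $(\log R)^2$ elements.

For $p\in\Pcal'$ choose such a set $S$ containing $p$. Write $y=T(F)t$, $t'=t\,t_St_{S'}^{-1}$ and $y'=T(F)t'$. By \eqref{eq:coord},
\[
\gamma_p:=\gamma_t\gamma_{t'}^{-1}=g_ik_y\,t_St_{S'}^{-1}\,k_{y'}^{-1}g_i^{-1}.
\]
This shows (b), (c), the congruence in (a), and that $\gamma_p\in\Gamma$. Finally $\ell(y)=\gamma_p\ell(y')\in\gamma_pZ'$. Since $y$ is not exceptional, $\gamma_pZ'=Z'$.
\end{proof}

From now on we assume the second alternative. By (c), the maps $p\gamma_p$ and $p\cdot\wedge^2\gamma_p$ are integral with respect to $L_{i,p}$. The reduction of $p\gamma_p$ has image $\ell_p(y)$. It does not vanish on $L_{i,p}\cap U_p^+$, since it sends $g'e$ to $ge$.

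Let $F_H=F$ if $H$ is orthogonal and $F_H=F[J]$ if $H$ is unitary. Let $\mathcal A\subset\End_{F_H}(U)$ be the $F_H$-algebra generated by the restrictions of the $\gamma_p$. It is spanned over $F_H$ by words of length at most $n^2$, so it has size $N^{O(1)}$. It is stable under adjoints, because $\gamma_p^*=\gamma_p^{-1}$. Hence it is semisimple.

\subsection{The symmetries act reducibly}
The end of the next proof is a variant of recognition theorems of Kostant and Gabber, see \cite[Ch.~1]{Katz}.

\begin{lemma}\label{lem:reducible}
We have $\mathcal A\neq\End_{F_H}(U)$.
\end{lemma}

\begin{proof}
Suppose otherwise. Let $\mathbf D\subset H$ be the Zariski closure of the group generated by the $\gamma_p$. It acts absolutely irreducibly on $U^+$, and it stabilizes $Z'$. Every element of $H(F)$ is semisimple. The eigenvalues of $\gamma_p$ lie in the torsion-free group $1+3\overline\Z_3$, so $\gamma_p$ generates a dense subgroup of a torus. Thus $\mathbf D$ is connected.

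Choose words $w_1,\dots,w_r$ of length at most $n^2$ such that the $w_bv_y$ form a basis of $U^+$. Some $r\times r$ minor of their coordinates is non-zero. After clearing the denominators given by Lemma~\ref{lem:symm}(b), it is an algebraic integer of norm at most $R^{O(1)}$. So only $O(\log R)$ primes divide this norm or those denominators. Choose $p\in\Pcal'$ outside this set. Then the $w_b$ preserve $L_{i,p}$, and the $w_bv_y$ form a basis of $L_{i,p}\cap U_p^+$. Hence for some $b$ the element $\gamma=\gamma_pw_b$ satisfies
\[
p\gamma v_y\equiv cv_y\not\equiv0\pmod p.
\]
So $\gamma$ has an eigenvalue of valuation $-1$ on $U_p^+$. Since $p\cdot\wedge^2\gamma$ is integral, its other eigenvalues on $V_p$ have valuation at least $0$. The eigenvalues are stable under inversion, so their valuations are $-1,0,\dots,0,1$.

Now extend scalars to $\overline\Q_p$. The Zariski closure of $\langle\gamma\rangle$ is cut out by the multiplicative relations between the eigenvalues, and the valuations respect these relations. So $\mathbf D$ has a cocharacter with weights $1,0,\dots,0,-1$ on $V$, whose vector $e_+$ of weight $1$ lies in $U^+$. Let $e_-$ have weight $-1$, and let $V_0$ be the space of weight $0$. The cocharacter grades $\hf$ and the Lie algebra $\df$ of $\mathbf D$ in degrees $-1,0,1$.

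By irreducibility, $e_+$ generates $U^+$ under $\df$. The line through $e_+$ is stable under $\df_0+\df_1$, so the Poincar\'e--Birkhoff--Witt theorem gives
\[
\df_{-1}e_+=U^+\cap V_0\supset\hf_{-1}e_+.
\]
The map $x\mapsto xe_+$ is injective on $\hf_{-1}\subset e_-\wedge V_0$. Hence $\df_{-1}=\hf_{-1}$. The trace form is definite over $F$, so it is non-degenerate on $\df$ and on $\hf$. It pairs the degrees $1$ and $-1$, and therefore $\df_1=\hf_1$.

Both for $\mathfrak{so}(U)$ and for $\mathfrak{gl}(U^+)$, the spaces $\hf_{\pm1}$ generate $[\hf,\hf]$. So $\mathbf D$ contains the derived group of $H$ and is transitive on $Z$. This contradicts $\mathbf DZ'=Z'$.
\end{proof}

\subsection{An intermediate subgroup of small height}

\begin{proof}[End of the proof of Proposition~\ref{prop:nonconc}]
Let $\mathcal C$ be the commutant of $\mathcal A$ in $\End_F(U)$. It has size $N^{O(1)}$ and is stable under adjoints. By Lemma~\ref{lem:reducible} and the double centralizer theorem, it strictly contains $F_H$.

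Let $\Phi\in\mathcal C\cap\End(L_i)$ have size $N^{O(1)}$. For every $p\in\Pcal'$ it commutes with $p\gamma_p$, so its reduction preserves $\ell_p(y)$. Thus the $2\times2$ minors of the coordinates of $v_y$ and $\Phi v_y$ are divisible by at least $(\log R)^2$ primes. Their norms are at most $R^{O(1)}$, so they vanish. Such elements $\Phi$ span $\mathcal C$. Hence $\mathcal C$ preserves $\ell(y)$ and its conjugate over $F$, and so it preserves $W_y$.

\textsc{Case 1:} \emph{$\mathcal C$ contains a self-adjoint element $\Phi\notin F$.} We may take $\Phi$ integral of size $N^{O(1)}$. Write $\Phi v_y=\alpha v_y$. Pairing with the conjugate of $v_y$ shows that $\alpha\in F$. As an eigenvalue of $\Phi$, the number $\alpha$ is integral and its conjugates are bounded by $N^{O(1)}$. So the $\alpha$-eigenspace $U'\subsetneq U$ has size $N^{O(1)}$. It contains $W_y$ and is $F_H$-stable. Put $H'=\SO(U')$ if $H$ is orthogonal and $H'=\Un(U',J)$ if $H$ is unitary.

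\textsc{Case 2:} \emph{All self-adjoint elements of $\mathcal C$ lie in $F$.} Then $\mathcal C$ contains a skew element $\Phi\notin F_H$ of size $N^{O(1)}$. If $H$ were unitary, $J\Phi$ would be self-adjoint, forcing $\Phi\in F_H$. So $H$ is orthogonal. The element $\Phi^2=-\Phi^*\Phi$ is self-adjoint and non-zero, so it lies in $F^\times$. Put $H'=\Un(U,\Phi)$.

In both cases $\SO(W_y)\subset H'\subsetneq H$ and $\height_{L_i}(H')\leq N^{O(1)}$. Write $y=T(F)t$ and $H''=\gamma_t^{-1}H'\gamma_t$. Then $T\subset H''\subsetneq H$. By hypothesis (ii) and \eqref{eq:htinv},
\[
X\leq\height_L(H'')=\height_{tL}(H'')=\height_{L_i}(H')\leq N^{O(1)}.
\]
This proves \eqref{eq:rec}.
\end{proof}

The proofs of Theorems~\ref{thm:Z}(1), \ref{thm:main} and \ref{thm:criterion} are now complete.

\section{The counterexamples}\label{sec:counter}

We prove Theorem~\ref{thm:Z}(2). Let $F=\Q$, let $n\geq4$ be even, and consider the lattices of rank $n$
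\[
L_0=\langle1,\dots,1,7,7\rangle,\qquad
L_1=\langle1,\dots,1\rangle\perp\begin{pmatrix}2&1\\1&4\end{pmatrix}\perp\langle7\rangle .
\]
The second one is the form in the theorem.

\subsection{The genus}
Over $\Z[\frac12]$ the binary block is $\langle2,14\rangle$. This is isometric to $\langle1,7\rangle$ over $\Z[\frac12]$, since $2$ is the norm of $(1+\sqrt{-7})/2$. At $2$ both lattices are odd and unimodular on the same space, so they are isometric \cite[93:16]{OM}. Thus they lie in one genus. At every prime all units are spinor norms \cite[92:5, 93:20]{OM}, so this genus is a single spin genus.

\subsection{The represented lattices}
Rotation by a right angle in consecutive pairs of coordinates is a complex multiplication $J_0$ on $L_0$ with square $-1$. Let $C\geq7$, and consider the finitely many hyperplanes orthogonal to non-zero vectors of $L_0$ of norm at most $C$. Choose $z\in L_0$ outside them and independent of the first basis vector $e_1$. The form on $\Z e_1+\Z z$ is equivalent to some $x^2+ay^2$, so it represents infinitely many primes. Each hyperplane meets this plane in a line. So there is $w\in L_0$ outside all the hyperplanes whose norm is a prime $p>7$.

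Put $N_0=\Z w+\Z J_0w\cong\langle p,p\rangle$ and $M=L_0\cap N_0^\perp$. Then $M$ is $J_0$-stable, it is primitive in $L_0$, and $\min(M)>C$. The lattice $N_0$ is primitive as well. Otherwise its saturation would be unimodular, hence spanned by vectors of norm $1$, and $w$ would be orthogonal to the last basis vector. For $n=4$, the lattice $M$ has determinant $49p^2$ and an isometry with square $-1$, so $M\cong\langle7p,7p\rangle$.

\subsection{The obstruction}
Suppose that $M$ embeds primitively in a lattice $L$ in the genus, with orthogonal complement $N$. We show that $L$ has an isometry with square $-1$.

We claim that for every prime $l\neq p$ we have $L_l=M_l\perp N_l$ with $N_l$ unimodular. Note that $L_l\cong M_l\perp\langle p,p\rangle$ abstractly. For $l\neq7$ the lattice $M_l$ is unimodular, and the claim is clear.

For $l=7$ write $M_7=M'\perp M''$ with $M'$ unimodular and $M''$ $7$-modular. Then $M'$ splits $L_7$, and by cancellation its complement $\Lambda$ is isometric to $\langle p,p\rangle\perp M''$. The form $\langle p,p\rangle$ is anisotropic modulo $7$. So every $v\in\Lambda$ with $7\mid Q(v)$ satisfies $\langle v,\Lambda\rangle\subset7\Z_7$. Hence the embedded copy of $M''$ splits $\Lambda$ \cite[82:15]{OM}. Comparing determinants proves the claim.

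At $p$ the lattice $L_p$ is unimodular. So $L_p/(M_p\perp N_p)$ is the graph of an anti-isometry between the discriminant groups $M_p^\#/M_p$ and $N_p^\#/N_p$. The same fact for $L_0$ shows that $M_p^\#/M_p\cong(\Z/p)^2$. Thus $N^\#/N\cong(\Z/p)^2$, and so $N\cong\langle p,p\rangle$. Let $J_N$ be a rotation of $N$ by a right angle.

Identify the two discriminant groups by the anti-isometry. Then $J_0$ and $J_N$ induce skew maps with square $-1$ on a non-degenerate plane over $\mathbb F_p$. The skew maps of such a plane form a line, so these two agree after possibly replacing $J_N$ by $-J_N$. Therefore $J_0|_M\oplus J_N$ preserves $L$. It is an isometry with square $-1$.

This isometry permutes the vectors of norm $1$ in $L$ in orbits of length $4$. But $L_1$ has exactly $2(n-3)\equiv2\pmod4$ such vectors. So $L_1$ does not primitively represent $M$, although its spin genus does. Since $C$ was arbitrary, Theorem~\ref{thm:Z}(2) follows.\qed

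\end{document}
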